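\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Global regularity of large solutions to the three-dimensional
Saint Venant--Kirchhoff system with viscoelastic term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The equations of motion of a three-dimensional Saint Venant--Kirchhoff solid with linear
Kelvin--Voigt viscosity are studied in the whole space and in clamped bounded domains.
If the Poisson ratio exceeds $7/32$, regular data of any size are shown to generate a
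unique global regular solution. Under the same condition, every finite-energy
equilibrium is shown to be locally Lipschitz.
\end{abstract}

\section{Introduction}

This paper deals with large solutions of the quasi-linear system of viscoelasticity
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
&\partial_t^2u-\nu\Delta\partial_tu=\dv DW(I+\nabla u),&& t>0,\ x\in\Omega,\\
&u=0,&& t>0,\ x\in\partial\Omega,\\
&u(0,x)=f_0(x),\quad \partial_tu(0,x)=f_1(x),&& x\in\Omega .
\end{aligned}
\right.
\end{equation}
Here $u=(u_1,u_2,u_3)$ is the displacement, $\nu>0$ is the viscosity, and $\Omega$ is either
$\R^3$ or a bounded domain in $\R^3$ with smooth boundary. The stored energy of main interest
is that of Saint Venant and Kirchhoff (see \cite{Ci}),
\begin{equation}\label{eq:svk}
W(F)=\frac\lambda2(\tr E)^2+\mu|E|^2,\qquad E=\frac12(F^TF-I).
\end{equation}
It is frame-indifferent, isotropic and non-convex. It differs by a quadratic polynomial from
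\[
W_4(F):=\frac\lambda8|F|^4+\frac\mu4|F^TF|^2 .
\]
Only the behavior of $W$ at large strain matters below, and our standing assumptions are
\begin{gather}
\mu\ge0,\qquad 9\lambda>7\mu,\label{eq:lame}\\
W\in C^\infty(\R^{3\times3}),\qquad D^2W(F)-D^2W_4(F)=o(|F|^2)\quad\text{as }|F|\to\infty.\label{eq:asym}
\end{gather}
For \eqref{eq:svk}, condition \eqref{eq:lame} says that the Poisson ratio
$\lambda/(2\lambda+2\mu)$ exceeds $7/32\approx0.22$. This includes the case $\lambda=\mu$
and the values near $0.3$ which are typical of metals.

In one space dimension, large data are well understood; see \cite{GMM}, \cite{An} and \cite{Pe}.
In several dimensions, global smooth solutions for small data were obtained by Ponce \cite{Po}
and by Kawashima and Shibata \cite{KS}. For quadratic nonlinearities in $\R^3$, Kagei and Takeda
\cite{KT} showed that three derivatives of $f_0$ and one of $f_1$ suffice, because the viscous
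term prevents any loss of derivatives.

For large data, Rybka \cite{Ry} treated globally Lipschitz stresses. Friesecke and Dolzmann
\cite{FD} constructed weak solutions for non-convex energies of polynomial growth. Kalantarov
and Zelik \cite{KZ} proved uniqueness of energy solutions of the scalar equation in three
dimensions when the energy grows with an exponent less than $6$. Global regularity in the plane was
studied by Pecher \cite{Pec}, Friedman and Ne\v cas \cite{FN} and Engler \cite{En}.
The work closest to ours is that of Koumatos, Lattanzio, Spirito and Tzavaras \cite{KLST},
on the torus. They showed that $H^1$ regularity of the strain propagates in dimensions two and three.
In dimension two they deduced global smoothness for a class of energies which contains
\eqref{eq:svk}.

In dimension three an $H^1$ bound falls half a derivative short of bounding the strain, and
the system has no maximum principle. Convexity of $W$ at infinity does not give Lipschitz bounds even
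for static vectorial problems \cite{SY,SS}. To our knowledge it has remained open whether a regular
solution of \eqref{eq:main}--\eqref{eq:svk} can become singular in finite time.
Our first result shows that it cannot, provided \eqref{eq:lame} holds.

\begin{thm}\label{thm:1}
Assume \eqref{eq:lame} and \eqref{eq:asym}. For all $f_0\in H^3\cap H^1_0$ and $f_1\in H^1_0$,
problem \eqref{eq:main} has a unique solution
\[
u\in C([0,\infty);H^3\cap H^1_0)\cap C^1([0,\infty);H^1_0).
\]
For each $T>0$ it satisfies
\begin{equation}\label{eq:bound}
\sup_{0\le t\le T}\bigl(\|\nabla u(t)\|_{L^\infty}+\|u(t)\|_{H^3}+\|\partial_tu(t)\|_{H^1}\bigr)\le C,
\end{equation}
where $C$ depends only on $T$, $\nu$, $W$, $\Omega$ and an upper bound for
$\|f_0\|_{H^3}+\|f_1\|_{H^1}$.
\end{thm}

In the whole space, all higher regularity persists.

\begin{thm}\label{thm:2}
Let $\Omega=\R^3$ and let $s\ge3$ be an integer. If $(f_0,f_1)\in H^s\times H^{s-2}$, then the
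solution of Theorem \ref{thm:1} belongs to $C([0,\infty);H^s)\cap C^1([0,\infty);H^{s-2})$.
If this assumption holds for every $s$, then $u\in C^\infty([0,\infty)\times\R^3)$.
\end{thm}

Our last result concerns equilibria, which need not be minimizers.

\begin{thm}\label{thm:3}
Assume \eqref{eq:lame} and \eqref{eq:asym}. Let $U\subset\R^3$ be open and let
$u\in W^{1,4}_{loc}(U;\R^3)$ be a weak solution of $\dv DW(I+\nabla u)=0$. Then $u$ is locally
Lipschitz. For concentric balls $\B_r\subset\B_{2r}\Subset U$,
\[
\|\nabla u\|_{L^\infty(\B_r)}^4\le C\Bigl(1+r^{-3}\int_{\B_{2r}}|\nabla u|^4\,dx\Bigr),
\]
where $C$ depends only on $W$.
\end{thm}

\begin{rem}
For \eqref{eq:svk}, ``Lipschitz'' cannot be replaced by $C^1$ in Theorem \ref{thm:3}.
Choose $0<s_1<s_2<1$ with $s_1^3-s_1=s_2^3-s_2$. Every deformation $(\phi(x_1),x_2,x_3)$ with
$\phi$ Lipschitz and $\phi'\in\{s_1,s_2\}$ a.e.\ is an equilibrium.
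Lipschitz bounds are known for energies that behave at infinity like a quadratic form or like a
function of $|F|$; see \cite{CE}, \cite{GM} and \cite{DSV}. The second case rests on Uhlenbeck's
theorem \cite{Uh}, which does not apply to $W_4$ when $\mu>0$. We follow the perturbation scheme
of these papers, with Proposition \ref{prop:decay} in place of that theorem.
\end{rem}

\begin{rem}
The proof of Theorem \ref{thm:1} works with $w=\nu\Delta u-\partial_tu$, which satisfies
\[
\partial_tw=-\dv DW(I+\nabla u).
\]
This unknown is a form of the transformation of Andrews, Pego and Rybka \cite{An,Pe,Ry}, and its
$L^2$ estimate is essentially the $H^1$ estimate of \cite{KLST}. We estimate instead
$\int|x-x_0|^{-\gamma}|w|^2dx$ for some $\gamma>1$, which controls $\nabla u(x_0)$.
Such weights were used for elliptic problems by Cordes \cite{Co} and Koshelev \cite{Ko}.
Pointwise inequalities modulo null Lagrangians were developed for functions of $|F|$ in \cite{BCDM}.
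The new ingredient is Proposition \ref{prop:point}, an inequality of this kind for the
matrix-valued nonlinearity $FF^TF$. Its constants are good enough to pass the value $\gamma=1$.
\end{rem}

\begin{rem}
The range $0\le\lambda\le7\mu/9$ is not settled here, and we do not claim that $7/9$ is optimal.
As in \cite{FD} and \cite{KLST}, the viscous stress is linear and hence not frame-indifferent,
and no constraint on $\det(I+\nabla u)$ is imposed.
\end{rem}

The plan of the paper is the following. Section 2 contains the notation, the local theory and some
standard estimates. The pointwise inequality is proved in Section 3, and its weighted consequences
in Section 4. Theorems \ref{thm:1} and \ref{thm:2} are proved in Section 5, and
Theorem \ref{thm:3} in Section 6.

\section{Preliminaries}

\subsection{Notation}
Repeated indices are summed. We write $P:Q=\tr(P^TQ)$, and $|\cdot|$ is the Euclidean norm of any array.
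The norm of $L^p(\Omega)$ is $\|\cdot\|_p$, and $H^1_0(\R^3)=H^1(\R^3)$.
The notation $a\approx b$ means $ca\le b\le Ca$. We put $G=\nabla u$, so that
$G_{\alpha i}=\partial_iu_\alpha$, and $G_\alpha=\nabla u_\alpha$ is the $\alpha$-th row of $G$.
The divergence of a matrix is taken row by row. Let
\[
\sigma(G):=DW_4(G)=\frac\lambda2|G|^2G+\mu\,GG^TG,\qquad S(G):=DW(I+G)-DW(I).
\]
The right-hand side of \eqref{eq:main} is $\dv S(\nabla u)$. By \eqref{eq:asym}, for every $\varepsilon>0$,
\begin{equation}\label{eq:DS}
|DS(G)-D\sigma(G)|\le\varepsilon|G|^2+C_\varepsilon .
\end{equation}
In particular $|S(G)|\le C(|G|+|G|^3)$. Moreover, for $K\in\R^{3\times3}$,
\begin{equation}\label{eq:convex}
\begin{split}
D\sigma(G)K:K&=\frac\lambda2\bigl(|G|^2|K|^2+2(G:K)^2\bigr)
+\mu\Bigl(|KG^T|^2+\frac12|G^TK+K^TG|^2\Bigr)\\
&\ge\frac\lambda2|G|^2|K|^2 .
\end{split}
\end{equation}
For $0\le\gamma\le3/2$ we set
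\[
[f]_\gamma^2:=\sup_{z\in\R^3}\int_\Omega|x-z|^{-\gamma}|f(x)|^2dx .
\]

\subsection{Local solutions}
In this subsection $s=3$ if $\Omega$ is bounded, and $s\ge3$ is any integer if $\Omega=\R^3$.
We put $\mathcal H_s=(H^s\cap H_0^1)\times(H^{s-2}\cap H^1_0)$. The absence of derivative loss in the
next lemma is the feature exploited in \cite{KT}. We give a proof that covers both kinds of domain.

\begin{lem}\label{lem:local}
For $(f_0,f_1)\in\mathcal H_s$, problem \eqref{eq:main} has a unique maximal solution with
$(u,\partial_tu)\in C([0,T^*);\mathcal H_s)$. It satisfies
$\partial_tu\in L^2(0,T;H^2)\cap H^1(0,T;L^2)$ for $T<T^*$.
If $T<\infty$ and $\|\nabla u(t)\|_\infty\le L$ on $[0,\min\{T,T^*\})$, then $T^*>T$.
In that case the $\mathcal H_s$ norm of $(u,\partial_tu)$ on $[0,T]$ is bounded in terms of $L$, $T$ and
the norm of the data.
\end{lem}

\begin{proof}
Consider first $\partial_t^2u-\nu\Delta\partial_tu=g$ with $g\in L^2(0,T;H^{s-2})$.
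Then $v=\partial_tu$ solves a heat equation with zero boundary values, so
\[
v\in C([0,T];H^{s-2}\cap H^1_0)\cap L^2(0,T;H^{s-1})\cap H^1(0,T;H^{s-3}).
\]
We have $u=f_0+\int_0^tv\,d\tau$ and
\[
\nu\Delta u(t)=\nu\Delta f_0+v(t)-f_1-\int_0^tg\,d\tau\in C([0,T];H^{s-2}).
\]
Elliptic regularity gives $u\in C([0,T];H^s)$ and
\begin{equation}\label{eq:linear}
\|(u,v)(t)\|_{\mathcal H_s}^2\le C_T\Bigl(\|(f_0,f_1)\|_{\mathcal H_s}^2+\int_0^t\|g\|_{H^{s-2}}^2d\tau\Bigr),
\end{equation}
with $C_T$ nondecreasing in $T$.

Since $H^{s-1}$ is an algebra and $S(0)=0$, the map $u\mapsto\dv S(\nabla u)$ is Lipschitz from bounded
subsets of $H^s$ to $H^{s-2}$. Moser's inequality \cite[Ch.~13]{Ta} gives
\[
\|\dv S(\nabla u)\|_{H^{s-2}}\le C(\|\nabla u\|_\infty)\|u\|_{H^s}.
\]
The contraction principle in $C([0,T];H^s\cap H_0^1)$ now gives a solution on an interval whose
length depends only on the norm of the data. Uniqueness and the last assertion follow from
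\eqref{eq:linear} and Gronwall's inequality.
\end{proof}

\subsection{Auxiliary estimates}

\begin{lem}\label{lem:aux}
Let $e^{t\Delta}$ be the Dirichlet heat semigroup of $\Omega$. Then
\begin{align}
&[f]_\gamma\le C(\|f\|_2+\|f\|_5),&&0\le\gamma\le3/2,\label{eq:25}\\
&\|e^{t\Delta}\dv h\|_5\le Ct^{-19/20}\|h\|_2,&&t>0,\ h\in H^1.\label{eq:heat}
\end{align}
For $1<\gamma\le3/2$, $u\in H^3\cap H_0^1$ and $x_0\in\Omega$,
\begin{equation}\label{eq:green}
|\nabla u(x_0)|^2\le C_\gamma\int_\Omega|x-x_0|^{-\gamma}|\Delta u|^2dx+C\|\Delta u\|_2^2 .
\end{equation}
\end{lem}

\begin{proof}
Estimate \eqref{eq:25} is H\"older's inequality, since $|x|^{-\gamma}\in L^{5/3}(\{|x|<1\})$.
For \eqref{eq:heat}, combine $\|e^{t\Delta}f\|_5\le Ct^{-9/20}\|f\|_2$ with the dual form of
$\|\nabla e^{t\Delta}f\|_2\le Ct^{-1/2}\|f\|_2$.

The gradient of the Green function of $\Omega$ is bounded by $C|x-x_0|^{-2}$; for bounded domains see
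\cite[Theorem 3.3]{GW}. Hence $|\nabla u(x_0)|\le C\int_\Omega|x-x_0|^{-2}|\Delta u|\,dx$.
Split the integral at $|x-x_0|=1$ and apply the Cauchy--Schwarz inequality. This gives \eqref{eq:green},
because $|x|^{\gamma-4}$ is integrable near $0$ when $\gamma>1$.
\end{proof}

We also use the bijection $V(F)=(1+|F|^2)^{1/2}F$ of $\R^{3\times3}$. It satisfies the
elementary relation (see \cite{GM})
\begin{equation}\label{eq:V}
|V(F)-V(F')|^2\approx(1+|F'|^2+|F-F'|^2)\,|F-F'|^2 .
\end{equation}

\section{Pointwise estimates for the elastic stress}

In this section we bound the quantity
\[
\T[u]:=\dv\sigma(\nabla u)\cdot\Delta u
\]
from below, modulo null Lagrangians. For vector fields $X,Y$ with values in $\R^3$, put
\[
N(X,Y):=\dv X\,\dv Y-\partial_kX_i\,\partial_iY_k,\qquad
\E_\gamma(X):=N(X,X)+\frac\gamma2|\nabla X|^2 .
\]
The form $N$ is symmetric. If $X$ and $Y$ are matrices, or families of matrices, then $N$ and
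$\E_\gamma$ are summed over all rows. Derivatives of functions of $G=\nabla u$ are computed by the chain
rule. Thus all statements of this section are algebraic relations between $\nabla u(x)$ and
$\nabla^2u(x)$, and they hold a.e.\ for $u\in W^{2,2}_{loc}$.

\begin{prop}\label{prop:point}
Assume \eqref{eq:lame}. There are $\gamma_0\in(1,3/2]$, $c>0$ and a $C^1$ map
$\X:\R^{3\times3}\to\R^{m\times3}$, positively homogeneous of degree two, such that
$|\nabla\X(G)|\approx|G||\nabla G|$ and, for $0\le\gamma\le\gamma_0$,
\begin{align}
\T[u]&\ge\E_\gamma(\X(G))+c|G|^2|\nabla G|^2,\label{eq:pointT}\\
|\Delta u|^2&\ge\E_\gamma(G)+\tfrac14|\nabla G|^2 .\label{eq:pointD}
\end{align}
\end{prop}

The proposition rests on the next two lemmas. We use the notation
\[
B=GG^T,\qquad A=G^TG,\qquad Z=|G|G,\qquad
M^{\alpha\beta}=G_\alpha\otimes G_\beta+G_\beta\otimes G_\alpha .
\]
The symbol $M$ stands for the family of the nine symmetric matrices $M^{\alpha\beta}$.
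A circle, as in $\mathring A$ and $\mathring M$, denotes the trace-free part of each matrix.
We have $\T=\frac\lambda2\T_1+\mu\T_2$, where
\[
\T_1=\dv(|G|^2G)\cdot\Delta u,\qquad \T_2=\dv(BG)\cdot\Delta u .
\]

\begin{lem}\label{lem:exchange}
{\rm(i)} For scalar functions $f,g$ and vector fields $X,Y$,
\begin{equation}\label{eq:exchange}
N(fX,gY)+N(gX,fY)=N(fgX,Y)+N(X,fgY).
\end{equation}
{\rm(ii)} For a field $P$ of symmetric matrices, $N(\mathring P,\mathring P)=N(P,P)$.
\end{lem}

\begin{lem}\label{lem:identity}
The following identities hold:
\begin{align}
\T_1&=\E_1(Z)+\tfrac12|G|^2|\nabla G|^2+\tfrac18|\nabla\tr B|^2,\label{eq:id1}\\
\T_1+2\T_2&=\tfrac12\E_1(\mathring M)+\E_1(\mathring A)+\tfrac5{12}|\nabla\tr B|^2+\tfrac56|\nabla B|^2 .\label{eq:id2}
\end{align}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:exchange}]
Put $\{\xi;X,Y\}=(\xi\cdot X)\dv Y-\xi_kX_i\partial_iY_k$. The product rule gives
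\[
\begin{split}
N(fX,gY)={}&fg\,N(X,Y)+g\{\nabla f;X,Y\}+f\{\nabla g;Y,X\}\\
&+(X\cdot\nabla f)(Y\cdot\nabla g)-(X\cdot\nabla g)(Y\cdot\nabla f).
\end{split}
\]
The last line is antisymmetric in $f$ and $g$. Hence both sides of \eqref{eq:exchange} equal
\[
2fg\,N(X,Y)+\{\nabla(fg);X,Y\}+\{\nabla(fg);Y,X\}.
\]
If $P$ is symmetric and $f$ is a scalar, then
$N(P,fI)=\partial_iP_{ji}\partial_jf-\partial_jP_{ji}\partial_if=0$. This applies also to $P=fI$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:identity}]
All terms vanish where $G=0$, so we may assume $G\ne0$.
Since $\partial_iG_{\alpha k}=\partial_kG_{\alpha i}$, every matrix field $P$ satisfies
\begin{equation}\label{eq:split}
\dv P\cdot\Delta u=N(P,G)+\partial_kP:\partial_kG .
\end{equation}
We first treat the terms containing $N$. Let $Y^{\alpha\beta j}=G_{\alpha j}G_\beta$, so that the $j$-th row of
$M^{\alpha\beta}$ is $Y^{\alpha\beta j}+Y^{\beta\alpha j}$. With $f=g$ and $X=Y$, identity \eqref{eq:exchange}
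reads $N(fX,fX)=N(f^2X,X)$. Therefore
\begin{equation}\label{eq:N1}
N(|G|^2G,G)=N(Z,Z)=N(Y^{\alpha\beta j},Y^{\alpha\beta j}).
\end{equation}
Next take $f=G_{\alpha j}$, $g=G_{\beta j}$, $X=G_\alpha$, $Y=G_\beta$ in \eqref{eq:exchange}, and sum over
$\alpha,\beta,j$. The $j$-th row of $A$ is $G_{\alpha j}G_\alpha$, so
\[
N(A,A)+N(Y^{\beta\alpha j},Y^{\alpha\beta j})=2N(BG,G).
\]
Adding \eqref{eq:N1}, we obtain
\begin{equation}\label{eq:N2}
N(|G|^2G,G)+2N(BG,G)=\tfrac12N(M,M)+N(A,A).
\end{equation}

We now compute the remaining terms. Fix $k$, let $K=\partial_kG$, and put
\[
a=|G|^2|K|^2,\quad b=(G:K)^2,\quad p=|KG^T|^2,\quad q=|G^TK|^2,\quad \vartheta=\tr(G^TKG^TK).
\]
Without summation over $k$, we have
\begin{align*}
\partial_k(|G|^2G):K&=a+2b,&\partial_k(BG):K&=p+q+\vartheta,\\
|\partial_kZ|^2&=a+3b,&|\partial_k\tr B|^2&=4b,\\
|\partial_kA|^2&=2q+2\vartheta,&|\partial_kB|^2&=2p+2\vartheta,\\
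|\partial_kM|^2&=4(a+b+p+q).
\end{align*}
For the last formula, write $\partial_kY^{\alpha\beta j}=K_{\alpha j}G_\beta+G_{\alpha j}K_\beta$. Then
$\partial_kY^{\alpha\beta j}\cdot\partial_kY^{\alpha\beta j}=2a+2b$ and
$\partial_kY^{\alpha\beta j}\cdot\partial_kY^{\beta\alpha j}=2p+2q$.

Since $a+2b-\frac12(a+3b)=\frac12a+\frac12b$, identity \eqref{eq:id1} follows from \eqref{eq:split} and
\eqref{eq:N1}. Similarly,
\[
(a+2b)+2(p+q+\vartheta)-\tfrac14|\partial_kM|^2-\tfrac12|\partial_kA|^2=b+p+\vartheta .
\]
So \eqref{eq:split} and \eqref{eq:N2} give
\[
\T_1+2\T_2=\tfrac12\E_1(M)+\E_1(A)+\tfrac14|\nabla\tr B|^2+\tfrac12|\nabla B|^2 .
\]
Finally, $\tr M^{\alpha\beta}=2B_{\alpha\beta}$ and $\tr A=\tr B$. By Lemma \ref{lem:exchange}(ii),
\[
\E_1(M)=\E_1(\mathring M)+\tfrac23|\nabla B|^2,\qquad
\E_1(A)=\E_1(\mathring A)+\tfrac16|\nabla\tr B|^2 .
\]
This proves \eqref{eq:id2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:point}]
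With $z=\Delta u$, we have
\[
\T_1=|G|^2|z|^2+G^Tz\cdot\nabla\tr B,\qquad
\T_2=|G^Tz|^2+z_\alpha G_{\beta i}\,\partial_iB_{\alpha\beta}.
\]
As $B$ is symmetric, the array $z_\alpha G_{\beta i}$ may be replaced by its symmetric part in
$(\alpha,\beta)$. That part has squared norm $\frac12(|G|^2|z|^2+|G^Tz|^2)$. By Young's inequality,
\begin{align*}
\T_2+\tfrac56|\nabla B|^2&\ge|G^Tz|^2-\tfrac3{20}\bigl(|G|^2|z|^2+|G^Tz|^2\bigr),\\
\tfrac16\T_1+\tfrac5{12}|\nabla\tr B|^2&\ge\tfrac16|G|^2|z|^2-\tfrac1{60}|G^Tz|^2 .
\end{align*}
The sum of the right-hand sides is nonnegative. Together with \eqref{eq:id2}, this yields
\begin{equation}\label{eq:76}
\tfrac76\T_1+3\T_2\ge\tfrac12\E_1(\mathring M)+\E_1(\mathring A).
\end{equation}
Let $\kappa=(9\lambda-7\mu)/18$, which is positive by \eqref{eq:lame}. Then
$\T=\kappa\T_1+\frac\mu3\bigl(\frac76\T_1+3\T_2\bigr)$. Define $\X(G)$ by stacking the rows of
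\[
\kappa^{1/2}Z,\qquad(\mu/6)^{1/2}\mathring M,\qquad(\mu/3)^{1/2}\mathring A .
\]
Then $\kappa|G|^2|\nabla G|^2\le|\nabla\X(G)|^2\le C_0|G|^2|\nabla G|^2$ for some $C_0$.
By \eqref{eq:id1} and \eqref{eq:76},
\[
\T\ge\E_1(\X(G))+\tfrac\kappa2|G|^2|\nabla G|^2 .
\]
Hence \eqref{eq:pointT} holds with $c=\kappa/4$ and $\gamma_0=\min\{3/2,\,1+\kappa/(2C_0)\}$.
Taking $P=G$ in \eqref{eq:split} gives $|\Delta u|^2=\E_\gamma(G)+(1-\frac\gamma2)|\nabla G|^2$,
which implies \eqref{eq:pointD}.
\end{proof}

\section{Weighted estimates}

We now integrate Proposition \ref{prop:point} against singular weights, up to the boundary.

\begin{prop}\label{prop:weight}
Let $\gamma\in\{0,\gamma_0\}$ and $x_0\in\Omega$. There is a weight $\omega$ on $\Omega$ such that
\begin{equation}\label{eq:omega}
\omega(x)\ge c|x-x_0|^{-\gamma},\qquad\int_\Omega\omega|f|^2dx\le C[f]_\gamma^2\quad\text{for all }f,
\end{equation}
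and such that every $u\in H^3\cap H_0^1$ satisfies
\begin{align}
\int_\Omega\omega\,\T[u]\,dx&\ge c\int_\Omega\omega|G|^2|\nabla G|^2dx-C\bigl[\,|G|^2\bigr]_\gamma^2,\label{eq:wT}\\
\int_\Omega\omega|\Delta u|^2dx&\ge c\int_\Omega\omega|\nabla G|^2dx-C[G]_\gamma^2 .\label{eq:wD}
\end{align}
The constants $c,C>0$ depend only on $\lambda$, $\mu$ and $\Omega$.
\end{prop}

We need two lemmas. The first uses comparison with harmonic extensions, as in Morrey's Dirichlet growth
argument \cite{Mo}. Its constant $1/2$ is where the dimension enters.

\begin{lem}\label{lem:sphere}
Let $X\in H^1(\B_R;\R^3)$. For a.e.\ $r\in(0,R)$ and the concentric ball $\B_r$,
\begin{equation}\label{eq:sphere}
\int_{\B_r}N(X,X)\,dx\ge-\frac r2\int_{\partial\B_r}|\nabla X|^2dS .
\end{equation}
Consequently, if $X\in H^1(\R^3;\R^3)$, $\gamma\ge0$ and $|x-z|^{-\gamma}|\nabla X|^2\in L^1(\R^3)$, then
\begin{equation}\label{eq:pos}
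\int_{\R^3}|x-z|^{-\gamma}\E_\gamma(X)\,dx\ge0 .
\end{equation}
\end{lem}

\begin{proof}
For a.e.\ $r$ the trace of $X$ belongs to $H^1(\partial\B_r)$. Let $\tilde X$ be its harmonic extension to $\B_r$.
Integration by parts and density show that $\int_{\B_r}N(\phi,Y)\,dx=0$ for $\phi\in H^1_0(\B_r)$ and
$Y\in H^1(\B_r)$. With $\phi=X-\tilde X$ and $Y=X+\tilde X$, we get
\[
\int_{\B_r}N(X,X)\,dx=\int_{\B_r}N(\tilde X,\tilde X)\,dx\ge-\int_{\B_r}|\nabla\tilde X|^2dx .
\]
Expand the components of the trace in spherical harmonics. Let $a_\ell$ be the squared $L^2$ norm, on the
unit sphere, of the part of degree $\ell$. Then
\[
\int_{\B_r}|\nabla\tilde X|^2dx=r\sum_{\ell\ge1}\ell a_\ell\le\frac r2\sum_{\ell\ge1}\ell(\ell+1)a_\ell
=\frac r2\int_{\partial\B_r}|\nabla_{\rm tan}X|^2dS .
\]
This proves \eqref{eq:sphere}. For $\gamma>0$, take the balls centered at $z$, multiply \eqref{eq:sphere} by
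$\gamma r^{-\gamma-1}$ and integrate over $(0,\infty)$. This gives \eqref{eq:pos}.
For $\gamma=0$ the integral in \eqref{eq:pos} vanishes.
\end{proof}

\begin{lem}\label{lem:cutoff}
Let $\gamma\in\{0,\gamma_0\}$, $z\in\R^3$ and $\rho=|x-z|^{-\gamma}$. Suppose either that $\chi$ is Lipschitz with
compact support and $u\in W^{2,6}$ near that support, or that $\chi\equiv1$ and $u\in H^3(\R^3)$. Then
\begin{align*}
\int\rho\chi^2\,\T[u]\,dx&\ge c\int\rho\chi^2|G|^2|\nabla G|^2dx-C\int\rho|\nabla\chi|^2|G|^4dx,\\
\int\rho\chi^2|\Delta u|^2dx&\ge c\int\rho\chi^2|\nabla G|^2dx-C\int\rho|\nabla\chi|^2|G|^2dx,
\end{align*}
where $c,C>0$ depend only on $\lambda$ and $\mu$.
\end{lem}

\begin{proof}
For every $\varepsilon>0$,
\[
\E_\gamma(\chi X)\le\chi^2\E_\gamma(X)+\varepsilon\chi^2|\nabla X|^2+C_\varepsilon|\nabla\chi|^2|X|^2 .
\]
Take $X=\X(G)$ or $X=G$. In both cases $\chi X\in H^1\cap W^{1,6}$, so \eqref{eq:pos} applies to each row of
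$\chi X$. The claims follow from \eqref{eq:pointT} and \eqref{eq:pointD}, with $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weight}]
If $\Omega=\R^3$, take $\omega=|x-x_0|^{-\gamma}$ and $\chi\equiv1$ in Lemma \ref{lem:cutoff}.

Let $\Omega$ be bounded. Since $W_4(GQ)=W_4(G)=W_4(-G)$ for orthogonal $Q$, the quantity $\T[u]$ is invariant under
isometries of the variable $x$ and under $u\mapsto-u$. Let $\eta\in(0,1)$. After a rigid motion, each boundary point
has a neighborhood $\mathcal U$ in which $\Omega$ is given by $x_3>\varphi(x')$, with
$\varphi\in C_c^\infty(\R^2)$ and $\|\nabla\varphi\|_\infty\le\eta$. The map $\Phi(x)=(x',x_3-\varphi(x'))$ is
a measure-preserving bi-Lipschitz map of $\R^3$. We may assume that $\Phi(\mathcal U)$ is a ball centered on $\{y_3=0\}$.

Let $\chi\in C_c^\infty(\mathcal U)$. Extend $\tilde u=u\circ\Phi^{-1}$ oddly, and $\tilde\chi=\chi\circ\Phi^{-1}$
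evenly, from the upper half of this ball. Since $\tilde u$ has zero trace on $\{y_3=0\}$, its extension belongs to $W^{2,6}$.
The functions $\T[\tilde u]$, $|\Delta\tilde u|$, $|\nabla\tilde u|$ and $|\nabla^2\tilde u|$ are even in $y_3$.
Apply Lemma \ref{lem:cutoff} with $z=\Phi(x_0)$ and fold the integrals onto the upper half ball.
We obtain the inequalities of that lemma for $\tilde u$ on the half ball, with the weight
\[
\tilde\rho(y)=|y-z|^{-\gamma}+|y-z^*|^{-\gamma},
\]
where $z^*$ is the reflection of $z$.

At corresponding points, the chain rule gives
\[
|\nabla u-\nabla\tilde u|\le\eta|\nabla\tilde u|,\qquad
|\nabla^2u-\nabla^2\tilde u|\le C\eta|\nabla^2\tilde u|+C_\eta|\nabla\tilde u| .
\]
Since $\T$ is quadratic in the gradient and quadratic in the Hessian, it follows that
\begin{align*}
|\T[u]-\T[\tilde u]|&\le C\eta|\nabla\tilde u|^2|\nabla^2\tilde u|^2+C_\eta|\nabla\tilde u|^4,\\
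\bigl||\Delta u|^2-|\Delta\tilde u|^2\bigr|&\le C\eta|\nabla^2\tilde u|^2+C_\eta|\nabla\tilde u|^2 .
\end{align*}
Fix $\eta$ small, depending only on $\lambda$ and $\mu$, and put $\rho=\tilde\rho\circ\Phi$. As $\Phi$ is bi-Lipschitz,
$\rho$ satisfies \eqref{eq:omega}. The preceding estimates show that \eqref{eq:wT} and \eqref{eq:wD} hold with
$\chi^2\rho$ in place of $\omega$. If $\chi\in C_c^\infty(\Omega)$, the same is true with $\rho=|x-x_0|^{-\gamma}$,
directly by Lemma \ref{lem:cutoff}.

Choose finitely many cut-off functions $\chi_j$ of these two kinds, independent of $x_0$, with
$\sum_j\chi_j^2=1$ on $\overline\Omega$. Let $\rho_j$ be the corresponding weights.
Then $\omega=\sum_j\chi_j^2\rho_j$ has the required properties.
\end{proof}

\section{Global existence of large solutions}

Let $u$ be the maximal solution of Lemma \ref{lem:local} with $s=3$, and put
\[
v=\partial_tu,\qquad w=\nu\Delta u-v .
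\]
Fix $T<\infty$. All estimates of this section hold for $0\le t<\min\{T,T^*\}$, with constants depending only on the
quantities listed in Theorem \ref{thm:1}.

\subsection{A priori estimates}

\begin{prop}\label{prop:evol}
Let $\gamma\in\{0,\gamma_0\}$, $x_0\in\Omega$, and let $\omega$ be the weight of Proposition \ref{prop:weight}. Then
\begin{equation}\label{eq:evol}
\frac d{dt}\int_\Omega\omega|w|^2dx\le C\int_\Omega\omega|w|^2dx
+C\Bigl([v]_\gamma^2+[G]_\gamma^2+\bigl[\,|G||v|\,\bigr]_\gamma^2+\bigl[\,|G|^2\bigr]_\gamma^2\Bigr).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:main}, $\partial_tw=-\dv S(G)$, so $w\in C^1([0,T^*);H^1)$. In view of \eqref{eq:25} and
\eqref{eq:omega} we may differentiate:
\[
\frac12\frac d{dt}\int_\Omega\omega|w|^2dx
=-\nu\int_\Omega\omega\,\dv S(G)\cdot\Delta u\,dx+\int_\Omega\omega\,\dv S(G)\cdot v\,dx .
\]
By \eqref{eq:DS} and Young's inequality, for every $\varepsilon>0$,
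\begin{align*}
\dv S(G)\cdot\Delta u&\ge\T[u]-(\varepsilon|G|^2+C_\varepsilon)|\nabla G|^2,\\
|\dv S(G)\cdot v|&\le(\varepsilon|G|^2+1)|\nabla G|^2+C_\varepsilon(1+|G|^2)|v|^2 .
\end{align*}
For small $\varepsilon$, the terms $\varepsilon|G|^2|\nabla G|^2$ are absorbed by \eqref{eq:wT}. The remaining multiple of
$\int\omega|\nabla G|^2dx$ is estimated by \eqref{eq:wD} and $\nu|\Delta u|\le|w|+|v|$. This gives \eqref{eq:evol}.
\end{proof}

The next lemma controls the velocity. Its $H^2$ bound corresponds to the estimate of \cite{KLST}.

\begin{lem}\label{lem:velocity}
We have $\|u(t)\|_{H^2}+\|v(t)\|_2+\|v(t)\|_5\le C$.
\end{lem}

\begin{proof}
Let $\tilde W(G)=W(I+G)-W(I)-DW(I):G$. By Taylor's formula, \eqref{eq:DS} and \eqref{eq:convex}, there is $C_1>0$ with
\[
\tilde W(G)+C_1|G|^2\approx|G|^2+|G|^4 .
\]
Multiplying \eqref{eq:main} by $v$ and using $\partial_tG=\nabla v$, we obtain
\[
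\frac d{dt}\int_\Omega\Bigl(\frac12|v|^2+\tilde W(G)+C_1|G|^2\Bigr)dx+\frac\nu2\|\nabla v\|_2^2\le C\|G\|_2^2 .
\]
By Gronwall's inequality and $u=f_0+\int_0^tv\,d\tau$,
\begin{equation}\label{eq:energy}
\|u\|_2+\|v\|_2+\|G\|_2+\|G\|_4+\int_0^t\|v\|_{H^1}^2d\tau\le C .
\end{equation}
Now use \eqref{eq:evol} with $\gamma=0$, in which case $\omega\approx1$. We have
$\||G||v|\|_2\le\|G\|_3\|v\|_6\le C\|v\|_{H^1}$, so the last term of \eqref{eq:evol} has bounded integral in time.
Hence $\|w\|_2\le C$, and so $\|u\|_{H^2}\le C$.

It follows that $\|S(G)\|_2\le C(\|G\|_2+\|G\|_6^3)\le C$. Duhamel's formula and \eqref{eq:heat} give
\[
\|v(t)\|_5\le\|f_1\|_5+C\int_0^t(t-\tau)^{-19/20}\|S(G(\tau))\|_2\,d\tau\le C .\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{thm:1} and \ref{thm:2}}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $\gamma=\gamma_0$. By Lemma \ref{lem:velocity} and \eqref{eq:25},
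\[
[v]_\gamma+[G]_\gamma+[w(0)]_\gamma\le C .
\]
Thus the last term of \eqref{eq:evol} is at most $C(1+\|G\|_\infty^2)$. Gronwall's inequality and \eqref{eq:omega} give,
uniformly in $x_0\in\Omega$,
\[
\int_\Omega|x-x_0|^{-\gamma}|w(t)|^2dx\le C+C\int_0^t\|G(\tau)\|_\infty^2d\tau .
\]
Since $\nu\Delta u=w+v$ and $\gamma>1$, we conclude from \eqref{eq:green} that
\[
\|G(t)\|_\infty^2\le C+C\int_0^t\|G(\tau)\|_\infty^2d\tau .
\]
The left-hand side is continuous in $t$, so $\|G(t)\|_\infty\le C$. By Lemma \ref{lem:local}, $T^*>T$ and
\eqref{eq:bound} holds. As $T$ was arbitrary, the solution is global.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By uniqueness, the maximal $\mathcal H_s$ solution coincides with the solution of Theorem \ref{thm:1} as long as it exists.
Its gradient is therefore bounded on bounded time intervals, and it is global by Lemma \ref{lem:local}.
If this holds for all $s$, smoothness in $t$ follows from the equation by induction.
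\end{proof}

\section{Boundedness of the strain in equilibrium}

In this section we prove Theorem \ref{thm:3} by comparison with the model system
\begin{equation}\label{eq:model}
\dv\sigma_*(\nabla h)=0,\qquad\sigma_*(F):=\sigma(F)+F .
\end{equation}
By \eqref{eq:convex}, we have $D\sigma_*(F)K:K\approx(1+|F|^2)|K|^2$. Hence
\begin{equation}\label{eq:mono}
(\sigma_*(F)-\sigma_*(F')):(F-F')\ge c|V(F)-V(F')|^2 .
\end{equation}
All balls below have the same center, and $\langle f\rangle_r$ denotes the mean of $f$ over $\B_r$.

\subsection{Decay estimate for the model system}

\begin{prop}\label{prop:decay}
Let $h\in W^{1,4}(\B_r;\R^3)$ be a weak solution of \eqref{eq:model}, and let $V_h=V(\nabla h)$.
For $0<\theta\le1/2$ and $F_0\in\R^{3\times3}$,
\[
\bigl\langle|V_h-\langle V_h\rangle_{\theta r}|^2\bigr\rangle_{\theta r}
\le C\theta^{\gamma_0-1}\bigl\langle|V_h-V(F_0)|^2\bigr\rangle_r .
\]
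\end{prop}

\begin{proof}
Let $\zeta$ be a cut-off function between $\B_{r/2}$ and $\B_r$. We test the differentiated system with
$\zeta^2(\partial_kh-F_0e_k)$. This is justified by difference quotients in the usual way
\cite[Ch.~8]{Gi}. It shows that $h\in W^{2,2}_{loc}$, that $(1+|\nabla h|)|\nabla^2h|\in L^2_{loc}$, and that
\begin{equation}\label{eq:cacc}
\begin{split}
\int_{\B_{r/2}}(1+|\nabla h|^2)|\nabla^2h|^2dx
&\le\frac C{r^2}\int_{\B_r}(1+|\nabla h|^2)|\nabla h-F_0|^2dx\\
&\le Cr\bigl\langle|V_h-V(F_0)|^2\bigr\rangle_r .
\end{split}
\end{equation}
In particular \eqref{eq:model} holds a.e. Multiplying it by $\Delta h$ gives $\T[h]+|\Delta h|^2=0$.

Let $X\in H^1_{loc}$ be obtained by stacking $\X(\nabla h)$ and $\nabla h$. By Proposition \ref{prop:point},
\[
\E_{\gamma_0}(X)\le0,\qquad|\nabla X|^2\approx(1+|\nabla h|^2)|\nabla^2h|^2\quad\text{a.e.}
\]
Put $J(\tau)=\int_{\B_\tau}|\nabla X|^2dx$. By \eqref{eq:sphere}, for a.e.\ $\tau\in(0,r)$,
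\[
\frac{\gamma_0}2J(\tau)\le-\int_{\B_\tau}N(X,X)\,dx\le\frac\tau2J'(\tau).
\]
Hence $\tau^{-\gamma_0}J(\tau)$ is nondecreasing. Since $|\nabla V_h|\le C|\nabla X|$, Poincar\'e's inequality gives
\[
\bigl\langle|V_h-\langle V_h\rangle_{\theta r}|^2\bigr\rangle_{\theta r}
\le\frac{C}{\theta r}J(\theta r)\le C\theta^{\gamma_0-1}r^{-1}J(r/2).
\]
We conclude by \eqref{eq:cacc}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}
Let $u$ be as in Theorem \ref{thm:3}. Put $V_u=V(\nabla u)$ and
\[
m(r)=|\langle V_u\rangle_r|,\qquad e(r)=\bigl\langle|V_u-\langle V_u\rangle_r|^2\bigr\rangle_r^{1/2}.
\]

\begin{lem}\label{lem:excess}
There are $\theta\in(0,1/2]$ and $L,C_2>0$, depending only on $W$, such that for $\B_r\Subset U$
\[
e(\theta r)\le\tfrac12e(r)+C_2\mathbf 1_{\{m(r)\le L\}} .
\]
\end{lem}

\begin{proof}
Choose $F_0$ with $V(F_0)=\langle V_u\rangle_r$. Let $h$ minimize $\int_{\B_r}(W_4(\nabla h)+\frac12|\nabla h|^2)dx$ in
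$u+W_0^{1,4}(\B_r)$, so that $h$ solves \eqref{eq:model}. Put $R=S-\sigma_*$ and
$d^2=\langle|V_u-V_h|^2\rangle_r$. Test the equations for $u$ and $h$ with $u-h$. By \eqref{eq:mono},
\[
cd^2\le\bigl\langle|R(\nabla u)-R(F_0)|\,|\nabla u-\nabla h|\bigr\rangle_r .
\]
Let $\psi=\max\{|\nabla u-F_0|,|\nabla h-F_0|\}$. By \eqref{eq:DS}, the integrand is at most
\[
4\varepsilon(|F_0|^2+\psi^2)\psi^2+C_\varepsilon\psi^2 .
\]
If $|F_0|^2>C_\varepsilon/\varepsilon$, then $C_\varepsilon\psi^2\le\varepsilon|F_0|^2\psi^2$. Otherwise we use
$C_\varepsilon\psi^2\le\varepsilon\psi^4+C_\varepsilon'$. By \eqref{eq:V},
\[
\bigl\langle(|F_0|^2+\psi^2)\psi^2\bigr\rangle_r\le C(e(r)^2+d^2).
\]
Moreover $m(r)=|V(F_0)|$ is an increasing function of $|F_0|$. So for small $\varepsilon$ there is $L_\varepsilon$ with
\[
d^2\le C\varepsilon\,e(r)^2+C_\varepsilon''\mathbf 1_{\{m(r)\le L_\varepsilon\}} .
\]
On the other hand, Proposition \ref{prop:decay} gives
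\[
e(\theta r)^2\le C\theta^{\gamma_0-1}(e(r)^2+d^2)+C\theta^{-3}d^2 .
\]
Since $\gamma_0>1$, the lemma follows by choosing first $\theta$ and then $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Center the balls at a Lebesgue point $x_0$ of $V_u$, with $\B_r(x_0)\Subset U$. Put $e_j=e(\theta^jr)$ and
$m_j=m(\theta^jr)$. Lemma \ref{lem:excess} gives $e_j\le e_*:=e_0+2C_2$ for all $j$. We also have
$|m_{j+1}-m_j|\le\theta^{-3/2}e_j$.

Fix $j$. Let $i$ be the largest index not exceeding $j$ with $m_i\le L$, and let $i=0$ if there is none.
For $i<l\le j$ we have $m_l>L$, and hence $e_{l+1}\le e_l/2$. Therefore
\[
m_j\le m_i+\theta^{-3/2}\sum_{l=i}^{j-1}e_l\le\max\{L,m_0\}+3\theta^{-3/2}e_* .
\]
Letting $j\to\infty$, we obtain $|V_u(x_0)|^2\le C(1+\langle|V_u|^2\rangle_r)$.
Since $|F|^4\le|V(F)|^2\le C(1+|F|^4)$, the estimate of the theorem follows.
\end{proof}

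\end{document}
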